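\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=(\arabic*)}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}

\title{Integration and sampling on algebraic manifolds\\ in singly exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
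\maketitle

\begin{abstract}
Take a subset of $\R^N$ defined by $s$ polynomial equations and inequalities of degree $D$ with coefficients of $\tau$ bits, together with a rational or Gibbs density on it. We show that $(\tau p)^{O(1)}(sD)^{O(N)}$ bit operations suffice to compute $p$ significant digits of the integral of the density and, on average, $p$ digits of an exactly distributed random point. The set may be singular, unbounded and of any codimension. The exponent has optimal order under the exponential time hypothesis. As a by-product, we compute the dimension of a semialgebraic set within the same bound.
\end{abstract}

\section{Introduction}

Many spaces on which one does statistics are cut out by polynomial equations. Conformation spaces of molecules and configuration spaces of linkages are examples. Such a space $\cM\subset\R^N$ rarely comes with a parametrization. Given a function $f\geq0$ on it, one would nevertheless like to
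\begin{enumerate}
\item evaluate $\int_\cM f(x)\dd x$, and
\item draw independent points of $\cM$ with density proportional to $f$.
\end{enumerate}

Breiding and Marigliano \cite[Theorem 1.1]{BM} reduce both tasks to intersecting $\cM$ with Gaussian affine-linear spaces. A weighted sum over the intersection is an unbiased estimator of the integral, and after a rejection step one of the intersection points has the required distribution. The number of linear spaces this takes depends on the geometry. Their variance bound and their rejection step need $\cM$ and $f$ to be bounded. Obtaining $p$ binary digits of the integral takes on the order of $4^p$ linear spaces. Even for a smooth compact surface, the number of rejections can be doubly exponential in $N$; see Section~\ref{sec:torus}.

We give a method whose cost is bounded in terms of the size of the input alone. It works as follows. A slicing formula expresses the integral as a limit of periods of smooth projective hypersurfaces. We compute these periods by following a linear differential equation from the Fermat hypersurface, where they are known. To sample, we bisect $\R^N$ repeatedly and use the integrals over the two halves to decide where to go. There is no rejection step. The difficulty is to bound the loss of precision along the differential equation and the speed of convergence of the limit. We obtain both bounds from the Schwarz lemma for variations of Hodge structure.

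A semialgebraic set in $\R^N$ has \emph{format} $(s,D,\tau)$ if it is given by a Boolean combination of at most $s$ polynomial equations and inequalities, counted with repetition, of degree at most $D$ and with integer coefficients of at most $\tau$ bits. We take $s,D,\tau\geq2$. Summing squares turns a system of equations into one equation, so the number of equations of a variety need not enter $s$. Integrals over an $n$-dimensional set refer to the Hausdorff measure $\vol_n$.

\begin{theorem}\label{thm:main}
Let $\cM\subset\R^N$ be a semialgebraic set of format $(s,D,\tau)$ and dimension $n\geq1$. Let $f=g\,e^{-E}\geq0$, where $g$ and $E$ are quotients of integer polynomials of degree at most $D$ with coefficients of at most $\tau$ bits, and the denominators do not vanish on $\cM$. Suppose that $Z=\int_\cM f(x)\dd x$ is neither zero nor infinite.

(1) A deterministic algorithm computes $\log Z$ with error at most $2^{-p}$ in
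\[
(\tau p)^{O(1)}\,(sD)^{O(N)}
\]
bit operations.

(2) An algorithm that uses fair coin flips produces a sequence of approximations to a random point $X\in\cM$ whose density is exactly $f/Z$. For every $p\geq 1$, the expected number of bit operations until all coordinates of $X$ are known to within $2^{-p}$ obeys the same bound.
\end{theorem}

The implied constants are absolute. The theorem does not ask $\cM$ to be smooth or bounded, its equations to have a Jacobian of the expected rank, or $f$ to be bounded. Arbitrary measurable functions are discussed in Section~\ref{sec:general}. The proof needs a lower bound for volumes, which has a consequence of independent interest.

\begin{theorem}\label{thm:gap}
Let $\cS\subset\R^N$ be a semialgebraic set of format $(s,D,\tau)$.

(1) If $n\geq1$ and $0<\vol_n(\cS)<\infty$, then $|\log\vol_n(\cS)|\leq\tau(sD)^{O(N)}$.

(2) The dimension of $\cS$ can be computed deterministically in $\tau^{O(1)}(sD)^{O(N)}$ bit operations.
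\end{theorem}

The earlier bounds for the dimension have an exponent that is quadratic in $N$ in the worst case; see \cite{LS}. The exponent in Theorem~\ref{thm:main} has the right order, for each degree $D\geq6$ separately.

\begin{proposition}\label{prop:eth}
Assume the randomized exponential time hypothesis. There is $c>0$ such that for no fixed $D\geq6$ can either task of Theorem~\ref{thm:main} be done in $\tau^{O(1)}D^{cN}$ bit operations. This holds already when $s=p=2$, $f=1$, and $\cM$ is a disjoint union of unit circles.
\end{proposition}

\subsection{Outline}
Section~\ref{sec:examples} contains examples, and Section~\ref{sec:prelim} collects the tools we need from real algebraic geometry and Hodge theory. The main estimates are in Section~\ref{sec:rational}. Theorem~\ref{thm:gap}, Theorem~\ref{thm:main} and Proposition~\ref{prop:eth} are proved in Sections~\ref{sec:gap}, \ref{sec:main} and \ref{sec:eth}. Section~\ref{sec:comparison} describes earlier work and what we borrow from it. Section~\ref{sec:discussion} states the limits of the results.

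\subsection{Notation}
We work with a parameter $K\geq2$. The letter $\kappa$ stands for $K^C$, where $C$ is an absolute integer constant that may grow from one occurrence to the next. A polynomial or matrix over $\Q$ or $\Q(i)$ has \emph{bit size} $\tau$ if its coefficients can be written over a common denominator using integers of modulus at most $2^\tau$. Degrees and bit sizes are meant as upper bounds. A \emph{box} is a product of intervals $(a_i,b_i]\cap\R$ with rational or infinite endpoints. We put $T=\Q\cap(0,1]$.

The symbol $\lim_{z\to0}$ denotes the limit along $z=2^{-j}$. In an iterated limit, an inner limit need only exist when the preceding variable is small enough, depending on the earlier ones.

\section{Examples}\label{sec:examples}

\subsection{A thin torus}\label{sec:torus}
Let $\cM\subset\R^{N-3}\times\R^3$ be given by
\[
2x_1=1,\qquad x_{i+1}=x_i^2\quad(1\leq i\leq N-4),\qquad(\|y\|^2+1-x_{N-3}^2)^2=4(y_1^2+y_2^2).
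\]
This is a torus of revolution with radii $1$ and $\varepsilon=2^{-2^{N-4}}$, and with area $4\pi^2\varepsilon$. By \cite[Theorem~1.1]{BM}, a Gaussian linear space meets a surface in at most $\vol_2(\cM)/2\pi$ points on average. Hence the method of \cite{BM} draws at least $2^{2^{N-4}}/2\pi$ linear spaces on average before it finds any point of $\cM$. Theorem~\ref{thm:main} gives $p$ digits of a uniform point in $p^{O(1)}2^{O(N)}$ expected operations.

\subsection{Gibbs densities}
The densities in the experiments of \cite{BM} all have the form required by Theorem~\ref{thm:main}. In particular, the Lennard-Jones energy $E$ of cyclohexane is a rational function. Applied to $e^{-\beta E}$, the theorem computes the free energy and samples the canonical ensemble. The cost is polynomial in the number of digits of the inverse temperature $\beta$.

\subsection{Measurable functions}\label{sec:general}
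Let $f\geq0$ be any integrable function on $\cM$. Choose a positive density $w$ to which Theorem~\ref{thm:main} applies, such as $w=e^{-\|x\|^2}$, and let $X$ be a sample from it. Then $(\int_\cM w)\,f(X)/w(X)$ is an unbiased estimator of $\int_\cM f$. If $V=\vol_n(\cM)$ is finite, we may take $w=1$. The variance is then at most $V^2\sup f^2$, and rejection sampling for $f$ accepts with probability $\int_\cM f/(V\sup f)$. The corresponding formulas in \cite{BM} have, in place of $V$, its upper bound
\[
\deg(\cM)\,\bigl(1+\sup\nolimits_\cM\|x\|^2\bigr)^{\frac{n+1}2}\,\pi^{\frac{n+1}2}\big/\,\Gamma(\tfrac{n+1}2).
\]

\section{Preliminaries}\label{sec:prelim}

We use freely that linear algebra over $\Q(i)$ and $\Q[t]$, the approximation of roots of univariate polynomials, and the evaluation of $\Gamma$ at rational points of $(0,1)$ take polynomial time.

\subsection{Semialgebraic sets}
We need the following three facts.
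\begin{enumerate}[label=(S\arabic*)]
\item A family of $s$ polynomials of degree $D$ and bit size $\tau$ realizes at most $(sD)^{O(N)}$ sign vectors on $\R^N$. They can be listed in $\tau^{O(1)}(sD)^{O(N)}$ bit operations \cite[Theorem 13.22]{BPR}.
\item Say that a family is \emph{adapted} to a set if the set is a union of connected components of realizations of its sign vectors. If $s$ polynomials of degree $D$ are adapted to $\cS\subset\R^N$, then some $(sD)^{O(1)}$ polynomials of degree $D^{O(1)}$ are adapted to the projection of $\cS$ to $\R^{N-1}$ \cite[Section 5.1]{BPR}.
\item The zero set of a real polynomial $Q$ has a finite stratification by semialgebraic $C^1$ manifolds that satisfies \emph{Thom's condition}. This means that if $x_k\to x$ with $Q(x_k)\neq0=Q(x)$, then every accumulation point of $\nabla Q(x_k)/\|\nabla Q(x_k)\|$ is normal to the stratum of $x$ \cite{KP,Loi}.
\end{enumerate}

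The first lemma is a form of the sign determination method of Ben-Or, Kozen and Reif \cite{BKR}.

\begin{lemma}\label{lem:signs}
Let $H_1,\dots,H_s$ be as in (S1), and put $H_J=\prod_{j\in J}H_j$. In $\tau^{O(1)}(sD)^{O(N)}$ bit operations one can find $(sD)^{O(N)}$ sets $J$ and rational numbers $c_J$ of bit size $(sD)^{O(N)}$ such that $\mathbf 1_{\{H_1>0,\dots,H_s>0\}}=\sum_Jc_J\sign H_J$ wherever no $H_j$ vanishes.
\end{lemma}
\begin{proof}
Let $\Sigma\subset\{\pm1\}^s$ be the set of realized sign vectors without zeros. The monomials $\sigma_J=\prod_{j\in J}\sigma_j$ span $\Q^\Sigma$. If $\mathcal B$ is a monomial basis of the span of those with $J\subset\{1,\dots,j\}$, then $\mathcal B\cup\sigma_{j+1}\mathcal B$ contains such a basis for $j+1$. After $s$ steps we have a monomial basis of $\Q^\Sigma$. The $c_J$ then solve a square linear system of size $|\Sigma|$ with coefficients $\pm1$.
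\end{proof}

\begin{lemma}\label{lem:finite}
Let $\cS\subset\R^N$ have format $(s,D,\tau)$ and dimension $n$. After a change of coordinates in $\mathrm{SL}_N(\mathbb Z)$ of bit size $2^{O(N)}\log(sD)$, the projection $\cS\to\R^n$ to the first $n$ coordinates has finite fibers.
\end{lemma}
\begin{proof}
If $n<N$, the product $P$ of the nonzero members of an adapted family vanishes on $\cS$. Choose $u\in\{0,\dots,\deg P\}^{N-1}$ such that the top-degree part of $P$ is nonzero at $(u,1)$. The projection along $(u,1)$ has finite fibers on $\cS$. Repeat this with the image. By (S2), all degrees that occur are at most $(sD)^{2^{O(N)}}$.
\end{proof}

\subsection{Periods of hypersurfaces}\label{sec:periods}
From here to the end of Section~\ref{sec:rational}, $m\geq3$ is odd, $d\geq2$ is even, and $K\geq d^m$. Let $F$ be a complex form of degree $d$ in $x_0,\dots,x_m$, with zero set $X_F\subset\PP^m(\C)$. Let $\Phi=\sum x_i^d$ be the Fermat form, and let $\Omega=\sum(-1)^ix_i\bigwedge_{j\neq i}\mathrm dx_j$. For $1\leq k\leq m+1$, let $S_k$ be the space of forms of degree $kd-m-1$. Its dimension is at most $(ed)^{m+1}\leq\kappa$.

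Call a monomial \emph{reduced} if all its exponents are at most $d-2$. Define a linear map $\mu_k\colon S_k\to S_k$ as follows. It fixes reduced monomials. It sends any other monomial $x^a$ to $x^ax_i^{1-d}\partial_iF/d$, where $i$ is the first index with $a_i\geq d-1$. Put
\[
\Delta(F)=\prod_{k=1}^{m+1}\det\mu_k .
\]
Then $\Delta(\Phi)=1$, and $\Delta(F+z\Phi)$ is monic in $z$. Suppose that $\Delta(F)\neq0$. Since $S_{m+1}$ has no reduced monomials, it lies in the Jacobian ideal of $F$, so $X_F$ is smooth. For each reduced monomial $x^a\in S_k$ put $\omega_a=x^a\Omega/F^k$. Let $\omega$ be the column of these forms and $r\leq d^m$ its length. We use three classical results.

\begin{enumerate}[label=(P\arabic*)]
\item The residue map identifies $H^m(\PP^m\setminus X_F,\C)$ with the primitive part $H_F$ of $H^{m-1}(X_F,\C)$. Monomial bases of the $S_k$ modulo the Jacobian ideal yield a basis of $H_F$. Moreover, $(k-1)\,q\,\partial_iF\,\Omega/F^k$ is cohomologous to $\partial_iq\,\Omega/F^{k-1}$ \cite{Gri}. The Hilbert function of the Jacobian ideal is the same for all smooth $X_F$, so the $\omega_a$ form a basis.

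\item Let $\lambda_F$ be the unique linear functional on forms of degree $(m+1)(d-2)$ that vanishes on the Jacobian ideal and takes the value $(d-1)^{m+1}$ at the Hessian determinant of $F$. This is the Grothendieck residue. For $x^a\in S_k$ and $x^b\in S_l$, the intersection number of the residues of $\omega_a$ and $\omega_b$ is zero if $k+l\leq m$. If $k+l=m+1$, it is
\[
\pm\frac{(2\pi i)^{m-1}\,d}{(k-1)!\,(l-1)!}\,\lambda_F(x^{a+b}),
\]
with a sign depending only on $k$ and $l$ \cite{CG}. Other normalizations of the residue change the power of $2\pi i$, which plays no role below.

\item Suppose that $F$ depends polynomially on $(z,v)$ and that $\Delta(F)\neq0$ on a product of two punctured discs around $0$. Then each period of $\omega_a$ is a finite sum of terms $z^\alpha v^\beta(\log z)^k(\log v)^l\,u(z,v)$. Here $k,l<r$, and $u$ is holomorphic on the product with at most poles along the axes. The exponents $\alpha,\beta\in[0,1)$ are rational, and $e^{2\pi i\alpha}$ and $e^{2\pi i\beta}$ are eigenvalues of the two monodromy operators. This combines the regularity and monodromy theorems \cite{Del,Sch}. The operators are integer $r\times r$ matrices, so $\alpha$ and $\beta$ have denominators at most $2r^2$.
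\end{enumerate}

Using $\mu_k^{-1}$, we write any $h\in S_k$ as a combination of reduced monomials plus $\sum q_i\partial_iF$. Then (P1) lowers the pole order of the second part. Expressing $h\Omega/F^k$ in the basis $\omega$ in this way uses each $\mu_j^{-1}$ at most once.

Now let $F$ and $h\in S_m$ depend polynomially on one or two parameters, with degree $K$ in them and bit size $\tau$, and let $t$ be one of the parameters. The reduction gives, in cohomology,
\begin{equation}\label{eq:GM}
\partial_t\omega=A\,\omega,\qquad h\Omega/F^m=c\,\omega .
\end{equation}
By Cramer's rule, $\Delta(F)$ and the entries of $\Delta(F)A$ and $\Delta(F)c$ are polynomials of degree $\kappa$ and bit size $\tau\kappa$. They are computable in $\tau^{O(1)}\kappa$ bit operations. The periods $Y=\int_\gamma\omega$ over a locally constant cycle satisfy $\partial_tY=AY$.

If $F$ has no real zero, the oriented manifold $\PP^m(\R)$ is such a cycle. Computing $\int_{\R^{m+1}}x^ae^{-\Phi}\dd x$ in polar coordinates gives
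\begin{equation}\label{eq:fermat}
\int_{\PP^m(\R)}\frac{x^a\Omega}{\Phi^k}=\frac{2^m}{d^m(k-1)!}\prod_{i=0}^m\Gamma\Bigl(\frac{a_i+1}d\Bigr)
\end{equation}
if all $a_i$ are even. Otherwise the integral is zero.

\subsection{The Hodge norm}
The \emph{Hodge norm} on $H_F$ is defined by $\|v\|^2=\sum|\int_{X_F}v^{p,q}\wedge\overline{v^{p,q}}|$. It equals the $L^2$ norm of the harmonic representative for the Fubini--Study metric. Hence it is at most the $L^2$ norm of any smooth representative. The next lemma is the distance-decreasing property of period maps \cite{Sch}. We need the dependence on $r$, so we repeat Simpson's argument \cite{Sim}; compare \cite{SS}.

\begin{lemma}\label{lem:schwarz}
Let $F_t$ be a holomorphic family with $\Delta(F_t)\neq0$ for $|t|<1$, and let $v$ be a flat section of $H_{F_t}$. Then $\|v(0)\|\leq e^{2m\sqrt r}\,\|v(t)\|$ for $|t|\leq\frac12$.
\end{lemma}
\begin{proof}
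By Griffiths transversality, the flat connection is $\nabla+\theta\dd t+\theta^*\dd\bar t$. Here $\nabla$ is unitary and preserves the Hodge decomposition, and $\theta$ maps $H^{p,q}$ to $H^{p-1,q+1}$. Flatness gives $\nabla_{\bar t}\,\theta=0$ and $[\nabla_t,\nabla_{\bar t}]=-[\theta,\theta^*]$. Therefore, in the Frobenius norm,
\[
\partial_t\partial_{\bar t}\log\|\theta\|^2\geq\|[\theta,\theta^*]\|^2/\|\theta\|^2\quad\text{where }\theta\neq0 .
\]
Let $P$ act as multiplication by $p$ on $H^{p,q}$. Then $\|\theta\|^2=-\tr(P[\theta,\theta^*])\leq m\sqrt r\,\|[\theta,\theta^*]\|$. So $u=\|\theta\|^2$ satisfies $\partial_t\partial_{\bar t}\log u\geq u/(m^2r)$, and Ahlfors' lemma yields $u\leq2m^2r/(1-|t|^2)^2$. Along a radius, the derivative of $\log\|v\|$ has modulus at most $2\|\theta\|$. Integrating from $0$ to $\frac12$ proves the claim.
\end{proof}

\section{Rational integrals}\label{sec:rational}

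This section proves a growth bound for the system \eqref{eq:GM}. We use it first to evaluate integrals of rational functions, and then to evaluate their limits.

\subsection{Growth of solutions}
The matrix $A$ is only bounded by $2^{\tau\kappa}$, so Gronwall's inequality would lose a whole exponential. We compare the basis $\omega$ with the Hodge norm instead. For $B\geq2$, call $F$ \emph{$B$-bounded} if its coefficients and $1/\Delta(F)$ have modulus at most $B$.

\begin{lemma}\label{lem:gram}
If $F$ is $B$-bounded, then the eigenvalues of the Gram matrix of $\omega$ for the Hodge norm lie in $[B^{-\kappa},B^\kappa]$.
\end{lemma}
\begin{proof}
It suffices to show that $\|\omega_a\|\leq B^\kappa$ and that the Gram determinant is at least $B^{-\kappa}$.

Cramer's rule for $\mu_{m+1}$ writes each $x_i^{(m+1)(d-1)}$ as $\sum_jq_j\partial_jF$ with coefficients at most $B^\kappa$. Hence $\|\nabla F\|\geq B^{-\kappa}$ on the unit sphere of $\C^{m+1}$. Put $\xi=\overline{\nabla F}/\|\nabla F\|^2$. By Taylor's formula there is $\varepsilon\geq B^{-\kappa}$ such that
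\[
\|w\xi(x)\|\leq\tfrac12\quad\text{and}\quad|F(x+w\xi(x))-w|\leq\tfrac12|w|
\]
whenever $\|x\|=1$, $F(x)=0$ and $|w|\leq\varepsilon$. The point $[x+w\xi(x)]\in\PP^m$ is unchanged by $(x,w)\mapsto(\zeta x,\zeta^dw)$ with $|\zeta|=1$. So taking $|w|=\varepsilon$ defines a map from a circle bundle over $X_F$ to $\PP^m\setminus X_F$. Shrinking $|w|$ deforms it into the boundary of a tubular neighborhood. Pull back $\omega_a$, integrate over the circles and divide by $2\pi i$. The result is a smooth closed form that represents the residue. Its pointwise norm is at most $B^\kappa$, because this bound holds for $\xi$, for the derivative of $\xi$, and for $|F|^{-k}$ on the circles. The volume of $X_F$ is $d\pi^{m-1}/(m-1)!$, so $\|\omega_a\|\leq B^\kappa$.

In an orthonormal basis adapted to the Hodge decomposition, the intersection form has a unitary matrix. Hence the Gram determinant of any basis equals the modulus of the determinant of its intersection matrix. Let $\phi(t)$ be the latter determinant for the basis $\omega$ and the form $F_t=(1-t)\Phi+tF$. Put $\delta(t)=\Delta(F_t)$. By (P2), the intersection matrix is block anti-triangular, and its anti-diagonal blocks are given by $\lambda_{F_t}$. This functional is the unique solution of a linear system whose size and degree in $t$ are at most $\kappa$. So $\phi$ is a rational function of degree $\kappa$. It is finite and nonzero wherever $\delta\neq0$. At $t=0$ the anti-diagonal blocks are monomial matrices with $\lambda_\Phi(\prod x_i^{d-2})=d^{-m-1}$, so $|\phi(0)|\geq2^{-\kappa}$.

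Write $\delta(t)=\prod(1-t/\zeta)$. Its coefficients are at most $B^\kappa$, so $|1-1/\zeta|\leq B^\kappa$ for each root. Since $|\delta(1)|\geq1/B$, we also have $|1-1/\zeta|\geq B^{-\kappa}$. Finally, $\phi(1)/\phi(0)$ is a product of at most $\kappa$ factors $(1-1/\zeta)^{\pm1}$. Thus $|\phi(1)|\geq B^{-\kappa}$.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $F_t$ be a polynomial family with $\Delta(F_t)\neq0$ for $|t-t_0|<2\rho$, and let $W$ solve $W'=AW$ with $W(t_0)=\mathbf 1$. If $|t-t_0|\leq\rho$ and both $F_{t_0}$ and $F_t$ are $B$-bounded, then $\|W(t)\|\leq B^\kappa$.
\end{proposition}
\begin{proof}
The flat transport of $\omega_a(t)$ to $t_0$ is $\sum_bW_{ab}(t)\,\omega_b(t_0)$. By Lemma~\ref{lem:schwarz} and the upper bound in Lemma~\ref{lem:gram}, its Hodge norm is at most $B^\kappa$. The lower bound in Lemma~\ref{lem:gram} then bounds its coordinates.
\end{proof}

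\subsection{Evaluation}

\begin{proposition}\label{prop:eval}
Let $F$ and $h\in S_m$ have rational coefficients of bit size $\tau$. Suppose that $F>0$ on $\R^{m+1}\setminus\{0\}$ and $\Delta(F)\neq0$. Then $\int_{\PP^m(\R)}h\Omega/F^m$ can be computed to within $2^{-p}$ in $(\tau p)^{O(1)}\kappa$ bit operations.
\end{proposition}
\begin{proof}
Let $F_t=(1-t)\Phi+tF$ and $\delta(t)=\Delta(F_t)$. If $0\leq\operatorname{Re}t\leq1$, then $\operatorname{Re}F_t>0$ at nonzero real points. So $Y(t)=\int_{\PP^m(\R)}\omega$ is defined on this strip. We know $Y(0)$ from \eqref{eq:fermat}, and by \eqref{eq:GM} it suffices to compute $Y(1)$ to within $2^{-p-\tau\kappa}$.

The polynomial $\delta$ has at most $\kappa$ roots, and their distance from $0$ and from $1$ is at least $2^{-\tau\kappa}$. After approximating them, we can choose $t_*=\frac12+iy$ with $y\in(0,1]$ of bit size $O(\log K)$ as follows. Seen from $0$, and also from $1$, the point $t_*$ makes an angle of at least $1/\kappa$ with every root. A point $t\in[0,t_*]$ then has distance at least $(|t|+2^{-\tau\kappa})/\kappa$ from the roots. The same holds on $[t_*,1]$ with $|1-t|$ in place of $|t|$. We can therefore subdivide these two segments by at most $\tau\kappa$ points $t_j\in\Q(i)$ of bit size $\tau\kappa$, such that no root is within $4|t_{j+1}-t_j|$ of $t_j$.

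On the disc $|t-t_j|\leq2|t_{j+1}-t_j|$ we have $|\delta(t)|\geq2^{-\deg\delta}|\delta(t_j)|\geq2^{-\tau\kappa}$. By Proposition~\ref{prop:stable}, the fundamental matrix $W_j$ normalized at $t_j$ is bounded by $2^{\tau\kappa}$ there. By Cauchy's estimate, its Taylor polynomial of order $q$ gives $W_j(t_{j+1})$ with error at most $2^{\tau\kappa-q}$.

We compute this Taylor polynomial exactly from $\delta W_j'=(\delta A)W_j$. Expand this equation at $t_j$, clear denominators, and let $\delta_0$ be the constant coefficient in front of $W_j'$. By induction, the $l$-th Taylor coefficient of $W_j$ times $l!\,\delta_0^l$ has entries in $\mathbb Z[i]$ of bit size $(\tau l)^{O(1)}\kappa$.

Finally, $Y(1)$ is obtained from $Y(0)$ by applying at most $\tau\kappa$ matrices of norm at most $2^{\tau\kappa}$. So it suffices to take $q=p+\tau^2\kappa$ and to know $Y(0)$ to $q$ digits.
\end{proof}

\subsection{Limits}

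\begin{definition}\label{def:rational}
A \emph{rational integral of size $(K,\tau)$} in $\ell\leq6$ parameters is a sum
\[
I(z)=\sum_j\int_{\PP^m(\R)}\frac{h_j(x,z)\,\Omega}{F_j(x,z)^m},\qquad z\in(0,1]^\ell,
\]
of at most $K$ terms, where $F_j$ is a form of degree $d$ in $x$ and $h_j\in S_m$. The coefficients of $F_j$ are polynomials in $z$ over $\Q$, and those of $h_j$ are Laurent polynomials. They have bit size $\tau$ and exponents of modulus at most $K$. We require that
\begin{enumerate}[label=(\alph*)]
\item $F_j\geq2^{-\tau}(z_1\cdots z_\ell)^K\,\Phi$ on $\R^{m+1}\times(0,1]^\ell$, and
\item $\Delta(F_j)$ is a nonzero polynomial in $z$.
\end{enumerate}
\end{definition}

The next proposition turns convergence into a rate of convergence. The bound is proportional to the size $S$ of the function itself. This is what will give the lower bound in Theorem~\ref{thm:gap}.

\begin{proposition}\label{prop:rate}
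Let $I(z,w)$ be a rational integral of size $(K,\tau)$, and suppose that $\Psi(z)=\lim_{w\to0}I(z,w)$ exists for all $z\in T$. There is $\rho\in[2^{-\tau\kappa},\frac14]$ with the following properties.

(1) On $T\cap(0,2\rho)$, the function $\Psi$ agrees with an analytic function on $(0,2\rho)$.

(2) Suppose that the sequence $\Psi(2^{-j})$ is bounded and that $|\Psi|\leq S$ on $T\cap[\rho/2,2\rho]$. Then $\Psi_0=\lim_{z\to0}\Psi(z)$ exists, and
\[
|\Psi_0|\leq2^{\tau\kappa}S,\qquad|\Psi(z)-\Psi_0|\leq2^{\tau\kappa}S\,z^{1/\kappa}\quad\text{for }z\in T\cap(0,\rho].
\]
\end{proposition}
\begin{proof}
\emph{Step 1: a scalar equation.} Stack the period vectors of all summands into one vector $Y$. By \eqref{eq:GM}, we have $\partial_zY=AY$ and $I=c_0Y$, with $A$ block diagonal. Put $c_{i+1}=\partial_zc_i+c_iA$, so that $\partial_z^iI=c_iY$. We may assume $c_0\neq0$. Let $R\leq Kr$ be minimal such that $c_R=\sum_{i<R}b_ic_i$ with $b_i\in\Q(z,w)$. Then $I$ satisfies
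\begin{equation}\label{eq:scalar}
\partial_z^Ry=\sum_{i<R}b_i(z,w)\,\partial_z^iy .
\end{equation}
Inverting a nonzero maximal minor gives a right inverse $C$ of the matrix with rows $c_0,\dots,c_{R-1}$. All these rational functions have numerators and denominators of degree $\kappa$ and bit size $\tau\kappa$. Let $q\in\mathbb Z[z,w]$ be a common denominator with the same bounds that is divisible by all $\Delta(F_j)$.

Put $\Lambda=1+\deg_zq$. Among the monomials of $q$ of least degree in $w$, let $z^aw^b$ have least degree in $z$. If $|z|\leq1$ and $|w|\leq|z|^\Lambda$, every other monomial of $q$ has modulus at most $|z|\,|z^aw^b|$. So there is $\rho\in[2^{-\tau\kappa},\frac14]$ such that
\begin{equation}\label{eq:q}
|q(z,w)|\geq\tfrac12|z^aw^b|\quad\text{on}\quad\mathcal D=\{0<|z|<2\rho,\ 0<|w|<|z|^\Lambda\}.
\end{equation}

\emph{Step 2: the shape of $\Psi$.} In the coordinates $z$ and $v=w/z^\Lambda$, the domain $\mathcal D$ is a product of punctured discs. Apply (P3) and expand in $v$. This gives
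\[
I=\sum_{\beta,l}v^\beta(\log v)^l\,\Psi_{\beta,l}(z),
\]
where $l<r$ and $\beta$ runs through finitely many progressions $\beta_0+\mathbb N$ of rational numbers. For $z\in T\cap(0,2\rho)$, the limit as $w\to0$ exists. Looking at the dominant term, we find that $\Psi_{\beta,l}(z)=0$ if $\beta<0$, or if $\beta=0<l$. By analyticity these coefficients vanish identically. Hence, as $w\downarrow0$, the functions $I(\cdot,w)$ converge locally uniformly on the universal cover of $\{0<|z|<2\rho\}$. The limit $\Psi_{0,0}$ extends $\Psi$, and we call it $\Psi$ again. This proves (1). It also shows that
\begin{equation}\label{eq:nilsson}
\Psi(z)=\sum_{\alpha\in\mathcal A}\sum_{k<r}(z/\rho)^\alpha\log^k(z/\rho)\,u_{\alpha,k}(z).
\end{equation}
Here $\mathcal A$ is the set of fractions in $[0,1)$ with denominator at most $2r^2$, and each $u_{\alpha,k}$ is holomorphic on $|z|<2\rho$ except for a possible pole at $0$.

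\emph{Step 3: a doubling inequality.} For a point $z_0$ of the universal cover with $|z_0|=\rho$, let $M_k(z_0)$ be the maximum of $|\Psi|$ on $|z-z_0|\leq\rho/k$. We claim that
\begin{equation}\label{eq:doubling}
M_4(z_0)\leq2^{\tau\kappa}M_8(z_0).
\end{equation}
Put $\sigma=(\rho/2)^\Lambda$. For $|z-z_0|<\rho/2$ and $0<|w|\leq\sigma$, let $W(z,w)$ solve $\partial_zW=AW$ with $W(z_0,w)=\mathbf 1$. The entries $\phi_0,\dots,\phi_{R-1}$ of the row
\[
\phi(z,w)=c_0(z,w)\,W(z,w)\,C(z_0,w)
\]
are the solutions of \eqref{eq:scalar} with $\partial_z^j\phi_i(z_0,w)=\delta_{ij}$ for $j<R$. They are holomorphic and single-valued in $w$. By \eqref{eq:q} and Proposition~\ref{prop:stable},
\begin{equation}\label{eq:phi}
\|\phi(z,w)\|\leq2^{\tau\kappa}|w|^{-\kappa}\quad\text{for }|z-z_0|\leq\rho/4 .
\end{equation}

We show that the $b_i$ have no pole along $w=0$, following an idea of Grigoriev \cite{Yak}. By \eqref{eq:phi}, $\psi=w^\kappa\phi$ is a fundamental system that is holomorphic at $w=0$. If the functions $\psi_i(\cdot,0)$ satisfy a nontrivial linear relation over $\C$, replace one of the $\psi_i$ involved by the corresponding combination divided by $w$. This lowers the order in $w$ of the Wronskian by one, so the process stops. At the end the $\psi_i(\cdot,0)$ are linearly independent, and their Wronskian is not identically zero. Cramer's rule writes each $b_i$ as a holomorphic function divided by the Wronskian of $\psi$. So there is no pole along $w=0$.

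By \eqref{eq:q}, the $b_i$ are now holomorphic for $|z-z_0|<\rho/2$ and $|w|\leq\sigma$. Hence so is $\phi$. Apply \eqref{eq:phi} on $|w|=\sigma$ and use the maximum principle in $w$. This gives $\|\phi\|\leq2^{\tau\kappa}$ for $|z-z_0|\leq\rho/4$ and \emph{all} $|w|\leq\sigma$. Since $I(z,w)=\sum_i\phi_i(z,w)\,\partial_z^iI(z_0,w)$, letting $w\downarrow0$ yields $M_4(z_0)\leq2^{\tau\kappa}\max_{i<R}|\Psi^{(i)}(z_0)|$. Cauchy's estimate gives \eqref{eq:doubling}.

\emph{Step 4: conclusion.} Apply the two-constants theorem to the disc $|z-\rho|<\rho/4$ slit along $[7\rho/8,9\rho/8]$. It gives $M_8(\rho)\leq S^\vartheta M_4(\rho)^{1-\vartheta}$ with an absolute constant $\vartheta>0$. With \eqref{eq:doubling} we get $M_4(\rho)\leq2^{\tau\kappa}S$. If $z_0$ moves along the circle by at most $\rho/8$ to $z_0'$, then $M_8(z_0')\leq M_4(z_0)$. Using \eqref{eq:doubling} at most $\kappa$ times, we find that $|\Psi|\leq2^{\tau\kappa}S$ on the first $r|\mathcal A|$ turns around $|z|=\rho$.

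Fix $\varphi\in[0,1]$ and evaluate \eqref{eq:nilsson} at $z=\rho e^{2\pi i(\varphi+j)}$ for $0\leq j<r|\mathcal A|$. This is a square linear system for the values $u_{\alpha,k}(\rho e^{2\pi i\varphi})$. Its matrix has entries of modulus at most $2^\kappa$. By the confluent Vandermonde formula, the determinant has modulus at least
\[
\prod_{\alpha<\alpha'}|e^{2\pi i\alpha}-e^{2\pi i\alpha'}|^{r^2}\geq2^{-\kappa}.
\]
So $|u_{\alpha,k}|\leq2^{\tau\kappa}S$ on $|z|=\rho$.

Since $\Psi(2^{-j})$ is bounded, the dominant term of \eqref{eq:nilsson} shows that no $u_{\alpha,k}$ has a pole and that $u_{0,k}(0)=0$ for $k>0$. Thus $\Psi_0=u_{0,0}(0)$. By the maximum principle and the Schwarz lemma, $|\Psi_0|\leq2^{\tau\kappa}S$ and
\[
|\Psi(z)-\Psi_0|\leq2^{\tau\kappa}S\,(z/\rho)^{1/(2r^2)}\bigl(1+\log(\rho/z)\bigr)^r\quad\text{for }0<z\leq\rho .
\]
The right-hand side is at most $2^{\tau\kappa}Sz^{1/(4r^2)}$ after enlarging $\kappa$.
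\end{proof}

A rational integral $I(z)$ in one parameter can be viewed as constant in $w$. Definition~\ref{def:rational}(a) then allows $S=2^{\tau\kappa}$. So if $I_0=\lim_{z\to0}I(z)$ exists, we have
\begin{equation}\label{eq:one}
|I_0|\leq2^{\tau\kappa},\qquad|I(z)-I_0|\leq2^{\tau\kappa}z^{1/\kappa}\quad\text{for }0<z\leq2^{-\tau\kappa}.
\end{equation}
The exponents here are linear in $\tau$. This lets us merge several limits into one.

\begin{corollary}\label{cor:iterated}
Let $I$ be a rational integral of size $(K,\tau)$ in $2\leq\ell\leq6$ parameters. Suppose that no $\Delta(F_j)$ becomes the zero polynomial when $z_1\in T$ is fixed, and that
\[
\Psi(z_1)=\lim_{z_2\to0}\cdots\lim_{z_\ell\to0}I(z)
\]
exists for all $z_1\in T$.

(1) We have $|\Psi(1)|\leq2^{\tau\kappa}$, and $\Psi(1)$ can be computed to within $2^{-p}$ in $(\tau p)^{O(1)}\kappa$ bit operations.

(2) On $T\cap(0,2^{-\tau\kappa}]$, the function $\Psi$ agrees with an analytic function. If $|\Psi|\leq S$ on $T$, then $\Psi_0=\lim_{z\to0}\Psi(z)$ exists and $|\Psi(z)-\Psi_0|\leq2^{\tau\kappa}Sz^{1/\kappa}$ for all $z\in T$.
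\end{corollary}
\begin{proof}
Suppose that $\ell\geq3$. Fix $z_1\in T$. Then fix powers of two $z_2,\dots,z_{\ell-2}$, each small enough that the remaining limits exist and the $\Delta(F_j)$ stay nonzero. Put $z_{\ell-1}=2^{-k}$. For large $k$, what is left is a rational integral in $z_\ell$ of size $(K,k\kappa)$. By \eqref{eq:one}, it differs from its limit by at most $2^{k\kappa_0}z_\ell^{1/\kappa_0}$ when $z_\ell\leq2^{-k\kappa_0}$. Here $\kappa_0=K^{O(1)}$ does not depend on the fixed values.

Take an integer $\Lambda=K^{O(1)}$ that exceeds $2\kappa_0^2$ and the degrees of the $\Delta(F_j)$. For $z_\ell=z_{\ell-1}^\Lambda$, the difference tends to zero as $k\to\infty$. So this substitution removes one parameter without changing $\Psi$. It sends distinct monomials of $\Delta(F_j)$ to distinct monomials, so the hypotheses persist, now with size $(\kappa,\tau\kappa)$. After at most four substitutions we have $\ell=2$.

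Part (2) now follows from Proposition~\ref{prop:rate}; for $z>\rho$ the inequality is trivial. For part (1), put $z_1=1$ and use \eqref{eq:one}. It suffices to evaluate the integral at $z_2=2^{-(\tau+p)\kappa}$. This value is smaller than the modulus of every nonzero root of the $\Delta(F_j)$, so Proposition~\ref{prop:eval} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

From now on $K=(sD)^N$, so that $\kappa=(sD)^{O(N)}$. We first write volumes as limits of rational integrals. As in \cite{BM}, we count points on linear spaces of complementary dimension, but we use only coordinate directions. Let $e_c$ denote the sum of the principal $c\times c$ minors of a matrix, and let $\beta_c$ be the volume of the unit ball in $\R^c$.

\begin{lemma}\label{lem:slicing}
Let $Q\geq0$ be a polynomial on $\R^N$ with zero set $\mathcal Z$, and let $U$ be a bounded open semialgebraic set. Let $1\leq n\leq N$ and $c=N-n$. Suppose that all critical points of $Q$ in $\overline U$ lie in $\mathcal Z$, that $\dim(\mathcal Z\cap\overline U)\leq n$, and that $\dim(\mathcal Z\cap\partial U)<n$. Then
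\[
\beta_c\vol_n(\mathcal Z\cap U)=\lim_{\varepsilon\to0}\varepsilon^{-c}\int_{U\cap\{\|\nabla Q\|<\varepsilon\}}e_c(\nabla^2Q)\dd x .
\]
\end{lemma}
\begin{proof}
The domain of integration decreases to $\mathcal Z\cap U$, which settles the case $c=0$. Let $c\geq1$. Let $\mathcal Z_0$ be the set of points of $\mathcal Z\cap U$ near which $\mathcal Z$ coincides with an $n$-dimensional stratum from (S3). Its complement in $\mathcal Z\cap\overline U$ has dimension less than $n$.

Choose $n$ of the coordinates and write $x=(b,y)\in\R^n\times\R^c$. For $x\in\mathcal Z_0$, let $J(x)$ be the modulus of the determinant of the projection $\mathrm T_x\mathcal Z\to\R^n$. Complementary minors of an orthogonal matrix agree up to sign, so the projection $\mathrm N_x\mathcal Z\to\R^c$ of the normal space gives the same number. Put
\[
\Theta_\varepsilon(b)=\varepsilon^{-c}\int_{\{y\,:\,(b,y)\in U,\ \|\nabla Q\|<\varepsilon\}}\det(\nabla_y^2Q)\dd y .
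\]
By B\'ezout's theorem, a regular value of $y\mapsto\nabla_yQ$ has at most $(\deg Q)^c$ preimages. So $|\Theta_\varepsilon|\leq\beta_c(\deg Q)^c$ by the area formula.

By Sard's theorem, for almost all $b$ the slice $\{b\}\times\R^c$ meets $\mathcal Z\cap\overline U$ in finitely many points, all in $\mathcal Z_0$ and with $J>0$. The domain of $\Theta_\varepsilon(b)$ shrinks to these points. Let $x^*$ be one of them. For $\xi\in\R^c$, let $\|\xi\|_*$ be the length of the vector of $\mathrm N_{x^*}\mathcal Z$ that projects to $\xi$. Thom's condition gives
\[
\|\nabla Q\|=(1+o(1))\,\|\nabla_yQ\|_*\quad\text{as }(b,y)\to x^* .
\]
Thus $x^*$ is an isolated critical point of $Q(b,\cdot)$. It is a minimum, so $\nabla_yQ$ has local degree one there \cite{Ama}. Near $x^*$, the integral of $\det(\nabla_y^2Q)$ over $\{\|\nabla_yQ\|_*<\varepsilon\}$ therefore equals the volume of $\{\|\xi\|_*<\varepsilon\}$, which is $\beta_c\varepsilon^cJ(x^*)$. Passing to the domain $\{\|\nabla Q\|<\varepsilon\}$ changes the integral by $o(\varepsilon^c)$. Indeed, $\nabla_yQ$ maps the symmetric difference, with bounded multiplicity, into a shell of volume $o(\varepsilon^c)$.

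Hence $\Theta_\varepsilon(b)\to\beta_c\sum J(x^*)$. By dominated convergence and the area formula, $\int\Theta_\varepsilon\dd b\to\beta_c\int_{\mathcal Z_0}J^2$. Now sum over all choices of $n$ coordinates. The squares $J^2$ add up to one by the Cauchy--Binet formula.
\end{proof}

A \emph{family} $\cS_t\subset\R^N$ of format $(s,D,\tau)$ consists of the fibers of a set of this format in the variables $(x,t)$.

\begin{lemma}\label{lem:represent}
Let $\cS_t$ be a family of format $(s,D,\tau)$ with $\vol_n(\cS_t)<\infty$ for all $t\in T^2$, where $1\leq n\leq N$. Let $\mathcal O=\{x:x_i>a_i\text{ for all }i\}$, where each $a_i$ is $-\infty$ or rational of bit size $\tau$. In $\tau^{O(1)}\kappa$ bit operations one can construct a rational integral $I$ of size $(\kappa,\tau\kappa)$ such that
\[
\gamma\vol_n(\cS_t\cap\mathcal O)=\lim_{\eta\to0}\,\lim_{\varepsilon\to0}\,\lim_{\delta\to0}\,\lim_{w\to0}I(t,\eta,\varepsilon,\delta,w)\quad\text{for all }t\in T^2,
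\]
where $\gamma=\beta_{N-n}\,\pi^{N+1}\binom{4N}{2N}16^{-N}$. All its polynomials $\Delta(F_j)$ are monic in $w$.
\end{lemma}
\begin{proof}
By (S1), the family is a disjoint union of at most $\kappa$ realizations of sign vectors. We treat each of them separately and add the results. So let $\cS_t=\{Q=0,\ G_j>0\text{ for all }j\}$, where $Q$ is a sum of squares of degree $2D$ and there are at most $s$ polynomials $G_j$. Put $a_i(\eta)=a_i+\eta$ if $a_i$ is finite, and $a_i(\eta)=-1/\eta$ otherwise. Let
\[
U_\eta=\{x: G_j>\eta\text{ for all }j,\ \ Q<\eta,\ \ \eta\|x\|^2<1,\ \ x_i>a_i(\eta)\text{ for all }i\}.
\]
Fix $t$. As $\eta\downarrow0$, the sets $\{Q=0\}\cap U_\eta$ increase to $\cS_t\cap\mathcal O$. A polynomial has finitely many critical values. A semialgebraic function on $\cS_t$ has finitely many level sets of dimension $n$, since $\dim\cS_t\leq n$. So Lemma~\ref{lem:slicing} applies to $U_\eta$ for all small $\eta$.

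In its integral, substitute $x_i=a_i(\eta)+u_i^2+u_{N+i}^2$. This maps Lebesgue measure on $\R^{2N}$ to $\pi^N$ times Lebesgue measure on $\{x_i>a_i(\eta)\text{ for all }i\}$. We obtain
\[
\beta_c\,\pi^N\vol_n(\cS_t\cap\mathcal O)=\lim_{\eta\to0}\lim_{\varepsilon\to0}\int_{\{H_j>0\text{ for all }j\}}P\dd u,\qquad P=\varepsilon^{-c}e_c(\nabla_x^2Q),
\]
with $c=N-n$ and a bounded domain of integration. The $H_j$ are the polynomials $G_j-\eta$, $\eta-Q$, $1-\eta\|x\|^2$ and $\varepsilon^2-\|\nabla_xQ\|^2$, multiplied by $\eta^{4D}$ to clear denominators. There are at most $s+3$ of them. They have degree $8D$ in $u$, and $P$ has degree $4ND$ in $u$. For small $\eta$ and then small $\varepsilon$, no $H_j$ vanishes identically in $u$. Apply Lemma~\ref{lem:signs} to the $H_j$ in the variables $(u,t,\eta,\varepsilon)$. It writes the indicator function of the domain as $\sum_Jc_J\sign H_J$ for almost all $u$.

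Put $m=2N+1$ and $d=100sD$. With one more variable $y$, define
\[
F_J=(1+\delta\|u\|^{4D})(H_J^2+y^2)+w\Bigl(1+y^d+\sum u_i^d\Bigr),\qquad h_J=c_J\,P\,H_J^{2m-1},
\]
and let $I=\sum_J\int_{\R^m}h_J/F_J^m\dd u\dd y$. In $(u,y)$, the first summand of $F_J$ is nonnegative and has degree $68sD\leq d$, and $h_J$ has degree $66msD\leq md-m-1$. After homogenizing, $F_J$ is a nonnegative form plus $w\Phi$. So $I$ is a rational integral of size $(\kappa,\tau\kappa)$, and $\Delta(F_J)$ is monic in $w$.

For real $H\neq0$ we have $\int_\R H^{2m-1}(H^2+y^2)^{-m}\dd y=\gamma'\sign H$, where $\gamma'=\pi\binom{4N}{2N}16^{-N}$. The function $|P|\,(1+\delta\|u\|^{4D})^{-m}$ is integrable on $\R^{2N}$. Dominated convergence gives
\[
\lim_{w\to0}I=\gamma'\sum_Jc_J\int_{\R^{2N}}\frac{P\sign H_J}{(1+\delta\|u\|^{4D})^m}\dd u=\gamma'\int_{\{H_j>0\text{ for all }j\}}\frac{P\dd u}{(1+\delta\|u\|^{4D})^m}.
\]
Letting $\delta\to0$ completes the proof.
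\end{proof}

\begin{proposition}\label{prop:volume}
Let $1\leq n\leq N$. Suppose that all sets and families below have format $(s,D,\tau)$, and that the sets have finite $n$-volume for all parameters in $T$.

(1) We have $\vol_n(\cS)\leq2^{\tau\kappa}$. For a box $B$ of bit size $\tau$, the number $\vol_n(\cS\cap B)$ can be computed to within $2^{-p}$ in $(\tau p)^{O(1)}\kappa$ bit operations.

(2) Let $V(z)=\vol_n(\cS_z)$ or, more generally, suppose that $V(z)=\lim_{\lambda\to0}\vol_n(\cS_{z,\lambda})$ exists for all $z\in T$. Then $V$ agrees on $T\cap(0,2^{-\tau\kappa}]$ with an analytic function. If $V$ is bounded, then $V_0=\lim_{z\to0}V(z)$ exists and
\[
|V(z)-V_0|\leq2^{\tau\kappa}\,z^{1/\kappa}\,\sup V\quad\text{for all }z\in T .
\]
\end{proposition}
\begin{proof}
The indicator function of a box is a signed sum of at most $2^N$ indicator functions of sets $\mathcal O$. Combine Lemma~\ref{lem:represent} with Corollary~\ref{cor:iterated}, using a constant family for part (1).
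\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The upper bound in part (1) is in Proposition~\ref{prop:volume}. For the lower bound, apply Proposition~\ref{prop:volume}(2) to $\cS\cap\{z\|x\|^2<1\}$. It shows that this set has positive volume for $z=2^{-\tau\kappa}$. So we may assume that $\cS$ is bounded. By Lemma~\ref{lem:finite}, we may also assume that the projection $\cS\to\R^n$ has finite fibers. These reductions replace $\tau$ by $\tau\kappa$, and the change of coordinates alters volumes by a factor of at most $2^\kappa$.

Let $\chi(b)$ be the number of points in the fiber over $b\in\R^n$. This function is bounded, has bounded support and takes values in $\mathbb N$. A semialgebraic map with finite fibers preserves dimension, so $0<\|\chi\|_1\leq\vol_n(\cS)$. For a standard basis vector $\mathbf e$ of $\R^n$, consider the family
\[
\cS_{z,\lambda}=\{(b,\lambda y,\lambda y'):(b,y)\in\cS,\ (b+z\mathbf e,y')\in\cS\}\subset\R^{2N-n}.
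\]
After clearing powers of $\lambda$, it has format $(2s,2D,\tau\kappa)$. Its members are bounded and have dimension at most $n$, so their volumes are finite. The area formula and dominated convergence on $\cS_{z,1}$ give
\[
V(z)=\lim_{\lambda\to0}\vol_n(\cS_{z,\lambda})=\int_{\R^n}\chi(b)\,\chi(b+z\mathbf e)\dd b .
\]
The right-hand side is continuous in $z$ and attains its maximum $\|\chi\|_2^2$ at $z=0$. Proposition~\ref{prop:volume}(2) yields
\[
\|\chi-\chi(\cdot+z\mathbf e)\|_2^2=2\bigl(V_0-V(z)\bigr)\leq2^{\tau\kappa}z^{1/\kappa}\,\|\chi\|_2^2\quad\text{for }0\leq z\leq1 .
\]
By the triangle inequality there is $\rho\geq2^{-\tau\kappa}$ such that $\|\chi-\chi(\cdot+u)\|_2\leq\frac12\|\chi\|_2$ for all $u\in[0,\rho]^n$. For these $u$ we have $\int\chi(b)\chi(b+u)\dd b\geq\frac12\|\chi\|_2^2$. Integrating over $u$ and using $\chi^2\geq\chi$, we get
\[
\|\chi\|_1^2\geq\tfrac12\rho^n\|\chi\|_2^2\geq\tfrac12\rho^n\|\chi\|_1 .
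\]
Hence $\vol_n(\cS)\geq\rho^n/2\geq2^{-\tau\kappa}$.

For part (2), replace the part of $\cS$ outside the unit ball by its image under $x\mapsto x/\|x\|^2$. This makes $\cS$ bounded and preserves its dimension. If we know that $\dim\cS\leq n$, then $\vol_n(\cS)$ is finite, and it is positive exactly when $\dim\cS=n$. By part (1) and Proposition~\ref{prop:volume}(1), we can decide this with $p=\tau\kappa$. We do so for $n=N,N-1,\dots,1$ until a volume is positive. If all of them vanish, then (S1) decides whether $\cS$ is empty or of dimension zero.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

By Theorem~\ref{thm:gap} we may assume that $n$ is known. Let $\nu$ and $\mu$ be the measures on $\cM$ with densities $g$ and $f$. For a semialgebraic set $\mathcal U\subset\cM$ we have
\[
\nu(\mathcal U)=\vol_{n+1}\{(x,y):x\in\mathcal U,\ 0<y<g(x)\}.
\]
So Theorem~\ref{thm:gap}(1) and Proposition~\ref{prop:volume} apply to $\nu$, and likewise to any other nonnegative rational density of degree $O(D)$. Note that $\nu(E<u)\leq e^uZ$ is finite for every $u$.

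\emph{Normalizing the energy.} If $u$ is a positive integer with $\nu(E<-u)>0$, then $2^{-(\tau+\log_2u)\kappa}\leq e^{-u}Z$. This fails for large $u$. So $z\mapsto\nu(E<-1/z)$ vanishes near zero, and by analyticity it vanishes at $z=2^{-\tau\kappa}$. On the other hand, suppose that the monotone function $z\mapsto\nu(E<1/z)$ vanished at $2^{-\tau\kappa-1}$. Then it would vanish on $[2^{-\tau\kappa-1},2^{-\tau\kappa}]$, and by analyticity at all smaller $z\in T$. This contradicts $Z>0$. Hence
\[
\nu(E<-2^{\tau\kappa})=0<\nu(E<2^{\tau\kappa}).
\]
We can test volumes for vanishing, so bisection finds the largest integer $u_0$ with $\nu(E<u_0)=0$. Replace $E$ by $E-u_0$. This adds $u_0$ to $\log Z$ and replaces $\tau$ by $\tau\kappa$. Now $E\geq0$ holds $\nu$-almost everywhere, and $\nu(E<1)>0$. Theorem~\ref{thm:gap}(1) gives, for all integers $j\geq0$,
\begin{equation}\label{eq:energy}
Z\geq2^{-\tau\kappa},\qquad\mu(E\geq j)\leq\sum_{u\geq j}e^{-u}\,2^{(\tau+\log_2(u+1))\kappa}\leq2^{\tau\kappa-j}.
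\end{equation}

\emph{The mass of a box.} Let $q\geq1$ be an integer, $h=2^{-q}$ and $v\in[0,1]$. We have
\[
\frac1{j!\,h^j}\sum_{i=0}^j\binom ji\frac{(-1)^i}{1+ihv}=\frac{v^j}{\prod_{i=1}^j(1+ihv)},
\]
and the right-hand side is within $j^2h$ of $v^j$. Insert this into the Taylor polynomial of $e^{-v}$ of order $q$. We obtain rational numbers $c_0,\dots,c_q$ of bit size $q^{O(1)}$ with
\[
\Bigl|e^{-v}-\sum_{i=0}^q\frac{c_i}{1+ihv}\Bigr|\leq7\cdot2^{-q}\quad\text{for }v\in[0,1].
\]
Let $B$ be a box of bit size $b\geq 1$. By \eqref{eq:energy}, the number $\mu(B)$ is within $2^{\tau\kappa-q}$ of
\[
\sum_{u=0}^{q-1}\sum_{i=0}^qe^{-u}c_i\int_{\cM\cap B\cap\{u\leq E<u+1\}}\frac{g}{1+ih(E-u)}\dd x .
\]
Each integrand is a nonnegative rational function of degree $O(D)$. By Proposition~\ref{prop:volume}(1), we can compute $\mu(B)$ to within $2^{-p}$ in $(\tau bp)^{O(1)}\kappa$ bit operations. Since $Z\geq2^{-\tau\kappa}$, the same holds for $\mu(B)/Z$ and, with $B=\R^N$, for $\log Z$. This proves part (1).

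\emph{Tails.} Let $j\geq1$. Apply Proposition~\ref{prop:volume}(2) to $V(z)=\nu(E<j,\ z\|x\|\geq1)$, which tends to zero as $z\to0$. Together with \eqref{eq:energy}, it gives
\[
\mu(\|x\|\geq2^j)\leq2^{\tau\kappa-j}+2^{(\tau+\log_2j)\kappa}\,2^{-j/\kappa}.
\]
After enlarging $\kappa$, we conclude that
\begin{equation}\label{eq:tail}
\mu(\|x\|\geq2^j)\leq2^{-j/\kappa}Z\quad\text{for }j\geq\tau\kappa .
\end{equation}

\emph{The sampler.} We use the interval algorithm \cite{HH}. Build a binary tree of boxes with root $\R^N$ by splitting the coordinates in cyclic order. The line $\R$ is split at $0$. A half-line with endpoint $0$ is split at $\pm1$, a half-line with endpoint $a\neq0$ at $2a$, and a bounded interval at its midpoint. Boxes of depth $t$ have bit size $O(t)$. If $\|x\|<2^j$, then the box of depth $t_j=N(2j+p+2)$ containing $x$ has sides of length at most $2^{-p}$.

Attach the interval $[0,1)$ to the root. Recursively, divide the interval of a box between its two children, so that each box $B$ gets an interval of length $\mu(B)/Z$. Let $\xi\in[0,1)$ be uniform, with the coin flips as its binary digits. The algorithm descends along the boxes whose intervals contain $\xi$. This path passes through $B$ with probability $\mu(B)/Z$, so it has the same law as the path of a point with density $f/Z$. Hence the boxes almost surely shrink to a point $X\in\cM$ with this density.

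A step at depth $t$ compares $\xi$ with an endpoint, which is a sum of at most $t$ numbers $\mu(B)/Z$. We compute both sides with doubling precision until they are separated. If their distance is at least $2^{-q}$, this takes $(\tau tq)^{O(1)}\kappa$ bit operations. There are at most $2^{t_j+1}$ endpoints of depth at most $t_j$. So $\xi$ is within $2^{-t_j-j-2}$ of one of them with probability at most $2^{-j}$. Combine this with \eqref{eq:tail}. For every $j\geq\tau\kappa$, with probability at least $1-2^{1-j/\kappa}$, the algorithm reaches a box with sides at most $2^{-p}$ within $(\tau pj)^{O(1)}\kappa$ bit operations. Summing over $j$ bounds the expected cost by $(\tau p)^{O(1)}\kappa$. This proves part (2).\qed

\section{Proof of Proposition \ref{prop:eth}}\label{sec:eth}

The hypothesis is the randomized form of the one in \cite{IP}. It says that, for some $c_0>0$, no bounded-error randomized algorithm decides 3-SAT with $v$ variables in time $O(2^{c_0v})$.

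Fix $D\geq6$ and put $b=\lfloor\log_2(D/3)\rfloor$. Encode the $v$ Boolean variables as the binary digits of $k=\lceil v/b\rceil$ integers $x_i\in\{0,\dots,2^b-1\}$. By interpolation, each digit is a polynomial in $x_i$ of degree less than $2^b$. So the number of violated clauses is a polynomial $P(x)$ of degree less than $D$. Let $N=k+3$, and define $\cM\subset\R^N$ by
\[
\sum_{i=1}^k\prod_{j=0}^{2^b-1}(x_i-j)^2+w^2(w-1)^2+(y_1^2+y_2^2-1)^2=0,\qquad wP(x)+(1-w)\sum_{i=1}^kx_i<1 .
\]
After clearing denominators, this set has format $(2,D,v^{O(1)})$. It consists of one unit circle with $w=0$, and one unit circle with $w=1$ for each $x$ that satisfies the formula.

If the formula is unsatisfiable, then $\vol_1(\cM)=2\pi$ and every sample has $w=0$. Otherwise $\vol_1(\cM)\geq4\pi$, and a sample has $w=1$ with probability at least $\frac12$. So either task with $p=2$ decides satisfiability. In the case of sampling, we cut off long runs and repeat a constant number of times. Since $\log_2D\leq4b$, we have $D^{cN}=O(2^{4cv})$. The claim follows with $c=c_0/5$.\qed

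\section{Comparison with previous work}\label{sec:comparison}

Breiding and Marigliano \cite{BM} give exact formulas for all measurable functions, and each of their steps is one call to a polynomial solver. Section~\ref{sec:torus} shows that the number of steps has no singly exponential bound. Chalkis, Katsamaki and Tonelli-Cueto \cite{CKT} analyze sampling from a parametrized polynomial curve in the real number model. They reach total variation distance $2^{-p}$ at a cost polynomial in $p$, the degree and a condition number. We know of no earlier singly exponential bound for sampling from general algebraic manifolds.

The closest work on integration is by Lairez, Mezzarobba and Safey El Din \cite{LMS}; see also Ramesh and Weiss \cite{RW} for convex bodies. The idea of computing semialgebraic volumes through Picard--Fuchs equations is taken from \cite{LMS}. For a \emph{fixed} compact set of full dimension, their algorithm is quasi-linear in $p$, which is better than our bound. For varying input, they bound the algebraic subroutines by $(sD)^{O(N^2)}$ arithmetic operations, assuming a conjecture of Dimca. That bound does not cover the numerical integration of the differential equations. Propositions~\ref{prop:stable} and~\ref{prop:rate} provide this kind of control for our equations.

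For the dimension $n$ of a real algebraic set, quantifier elimination takes $D^{O(n(N-n))}$ arithmetic operations. Lairez and Safey El Din \cite{LS} survey these results and give a practical algorithm with exponent $O(nN)$. The elimination methods also work with arbitrary real coefficients, whereas Theorem~\ref{thm:gap} concerns integer input.

Several of our ingredients are known. Sert\"oz \cite{Ser} computes periods by deformation from the Fermat hypersurface, and Lauder \cite{Lau} uses a $p$-adic deformation to count points. Bostan, Lairez and Salvy \cite{BLS} show that Griffiths--Dwork reduction has singly exponential arithmetic cost. Continuation of solutions by Taylor series is analyzed in \cite{vdH}. A sharp form of the estimate behind Lemma~\ref{lem:schwarz} is in \cite{SS}. The absence of singular perturbations in Step~3 of Proposition~\ref{prop:rate} goes back to Grigoriev \cite{Yak} and is central to the work of Binyamini, Novikov and Yakovenko on zeros of Abelian integrals \cite{BNY}. Polynomial bounds for that problem are the subject of the recent preprint \cite{Abel}, which we do not use. Lemma~\ref{lem:slicing} is a variant of Fu's approximation of curvature measures by gradient graphs \cite{Fu}.

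\section{Discussion}\label{sec:discussion}

Integration and exact sampling on a semialgebraic set obey a bound of the same form as the standard one for deciding whether the set is empty. This is a statement about worst-case complexity. The constants in the exponents are large, we have not implemented the algorithms, and on well-scaled examples at low accuracy random slicing should be much faster. Theorem~\ref{thm:main} also needs a finite description of $\cM$ and $f$. A function given only as a black box still requires the Monte Carlo step of Section~\ref{sec:general}.

We leave two questions open. The first is whether the dependence on $p$ can be made quasi-linear while keeping the factor $\tau^{O(1)}(sD)^{O(N)}$. The second is whether the dimension can be found with $(sD)^{O(N)}$ arithmetic operations over an arbitrary real closed field.

\end{document}
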